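\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Top}{\mathcal T}
\newcommand{\Hil}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title[The speed of flame fronts]{The speed of flame fronts in the Michelson--Sivashinsky equation}
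\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast a solution of the Michelson--Sivashinsky equation $h_t+\frac12|\nabla h|^2=\Delta h+(-\Delta)^{1/2}h+f$ can propagate on a torus of side $2\pi L$. In every dimension, for every initial datum and every bounded forcing $f$, the slope is at most $C(L/t+\log^3L)$ and the time-averaged speed is at most $C\log^2L$. The second bound is optimal: we construct forced steady fronts with speed $\frac2{\pi^2}\log^2L$. In one dimension and without forcing the logarithm disappears. Every solution then has an asymptotic speed, which is the speed of a pole solution and never exceeds $\frac12$, and the pole solutions form an inertial manifold. The main new ingredients are one-sided estimates, obtained by two-point maximum principles in which convection absorbs the destabilizing nonlocal term, and, in one dimension, a factorization that makes the equation triangular in Fourier variables.
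\end{abstract}

\keywords{Michelson--Sivashinsky equation, flame speed, one-sided estimates, two-point maximum principle, global attractor, pole solutions}
\subjclass[2020]{35B40, 35B41, 35B45, 35K55, 35R11, 80A25}

\maketitle

\section{Introduction and main results}\label{sect-intro}

This paper is concerned with the long-time behaviour of the Michelson--Sivashinsky equation
\begin{equation}\label{eq.main}
 h_t+\tfrac12|\nabla h|^2=\Delta h+\Lambda h+f\quad\text{in }(0,\infty)\times\TT,\qquad h(0)=h_0,
\end{equation}
where $\Lambda:=(-\Delta)^{1/2}$, $\TT:=(\rr/2\pi L\zz)^d$, $d\ge1$, and
\begin{equation}\label{hyp}
 L\ge3,\qquad h_0\in C^1(\TT),\qquad f\in C^\infty([0,\infty)\times\TT),\qquad |f|\le F .
\end{equation}
The graph of $h$ represents a premixed flame front, the term $\Lambda h$ is the Darrieus--Landau instability, and $f$ accounts for external disturbances \cite{Siv77,MS77}. The physical dimension is $d=2$. If $\mean{\cdot}$ denotes the mean over $\TT$, then
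\begin{equation}\label{speed}
 -\frac d{dt}\mean h=\U-\mean f,\qquad \U(t):=\tfrac12\mean{|\nabla h(t)|^2}.
\end{equation}
Thus $\U$ is the speed that the front gains by wrinkling. We ask how large it can be when $L$ is large.

\subsection{Precedents}
For $d=1$ and $f=0$ the equation has finite-dimensional families of solutions, the \emph{pole solutions}
\begin{equation}\label{poles}
 h(t,x)=c(t)-2\sum_{j=1}^k\log\Big(\cosh\frac{b_j(t)}L-\cos\frac{x-a_j(t)}L\Big),\qquad b_j>0,
\end{equation}
found by Lee and Chen \cite{LC82} and by Thual, Frisch and H\'enon \cite{TFH85}. A steady front of this form travels with speed
\begin{equation}\label{Uk}
 U_k:=\frac{2k}L\Big(1-\frac kL\Big)\le\frac12 .
\end{equation}
The linear stability of these fronts was analysed by Vaynblat and Matalon \cite{VM00}, and their shape for large $L$ by Joulin and Denet \cite{JD08}.

It has long been debated whether pole solutions describe the behaviour of \emph{all} solutions. Computations in wide domains show an incessant creation of new wrinkles, and speeds larger than those in \eqref{Uk}; see \cite{GS90,OGKP97,Kar02}. This has been attributed to noise. Olami, Galanti, Kupervasser and Procaccia \cite{OGKP97} proposed that, in the presence of noise, the speed grows like a power of $L$.

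Much less has been proved for general data. For $d=1$, Granero-Belinch\'on and Hunter \cite{GH15} obtained global existence and a compact attractor. The energy methods behind such results, which originate in the study of the Kuramoto--Sivashinsky equation \cite{NST85,Goo94}, give bounds that grow like a power of $L$. For the one-dimensional Kuramoto--Sivashinsky equation they were improved to a power of $\log L$ by Otto \cite{Ott09}; see also \cite{GJO15}. We are not aware of an analogous result for \eqref{eq.main}. For $d\ge2$ the convective term no longer cancels in the energy estimate. Ibdah \cite{Ibd21} proved global regularity in every dimension when $\Lambda$ is replaced by a lower power of it, with bounds that grow in time. To our knowledge, no bound that is uniform in time was known for large solutions of \eqref{eq.main} with $d\ge2$.

\subsection{Heuristics and scope of the results}
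Without viscosity and forcing, \eqref{eq.main} is invariant under the scaling $\lambda^{-1}h(\lambda t,\lambda x)$, which preserves slopes. A wrinkle of size $r$ and slope $a$ is amplified by $\Lambda$ at the rate $1/r$, and flattened by convection at the rate $a/r$. Hence it should saturate at $a\approx1$, whatever its size. There are about $\log L$ dyadic scales between the viscous length $1$ and $L$. If their contributions add up, slopes are of order $\log L$ and the speed is of order $\log^2L$. If instead each scale multiplies the contribution of the previous ones by a constant, one gets a power of $L$. Scaling alone cannot decide between the two pictures.

We shall prove that the first picture gives the right order for the largest speed under bounded forcing, in every dimension. For $d=1$ and $f=0$ an algebraic structure takes over, and the answer is given exactly by \eqref{Uk}.

\subsection{Main results}
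We assume \eqref{hyp} throughout, and $h$ is the solution given by Proposition~\ref{local} below. Constants $C$ depend only on $d$ and $F$, and constants $C_L$ may also depend on $L$. None of them depends on $h_0$ or on the derivatives of $f$. When $f=0$ we regard \eqref{eq.main} as a semiflow on $X:=C^1(\TT)/\rr$, with norm $\|\nabla h\|_\infty$.

\begin{theorem}\label{thm.slope}
The solution of \eqref{eq.main} is global, and
\begin{equation}\label{slope}
 \|\nabla h(t)\|_\infty\le C\Big(\frac Lt+\log^3L\Big)\qquad\text{for all }t>0 .
\end{equation}
If $f=0$, the semiflow has a compact global attractor $\A\subset X$.
\end{theorem}

Estimate \eqref{slope} already excludes any power law for the speed. The next two results identify the correct power of the logarithm.

\begin{theorem}\label{thm.speed}
There is a constant $C$ such that, with $T_L:=CL\log^3L$,
\begin{equation}\label{one.sided.Lambda}
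 \Lambda h(t,x)\ge-C\log^2L\qquad\text{for all }t\ge T_L,\ x\in\TT,
\end{equation}
and
\begin{equation}\label{speed.bound}
 \frac1T\int_t^{t+T}\U(s)\,ds\le C\log^2L\qquad\text{for all }t,T\ge T_L .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm.sharp}
There are absolute constants $F_0$ and $L_0$ with the following property. For all $d\ge1$ and $L\ge L_0$ there exist $f,\phi\in C^\infty(\TT)$, with $|f|\le F_0$, such that
\[
 h(t,x)=\phi(x)-\frac2{\pi^2}\,t\log^2L
\]
solves \eqref{eq.main}. In particular, $\U\ge\frac2{\pi^2}\log^2L-F_0$ for this solution.
\end{theorem}

For $d=1$ and $N\in\mathbb N$, let $\M_N\subset X$ be the set of those $h$ for which $e^{-h/2}$ is a trigonometric polynomial of degree at most $N$. It is a smooth manifold of dimension $2N$, parametrized by the positive trigonometric polynomials of mean one. By the Fej\'er--Riesz theorem, its elements are the functions \eqref{poles} with $k\le N$.

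\begin{theorem}\label{thm.1d}
Let $d=1$, $f=0$ and $N:=\lfloor L\rfloor$.
\begin{enumerate}
\item[(i)] For every $h_0$ there is $k\in\{0,\dots,N\}$ such that
\[
 \lim_{T\to\infty}\frac1T\int_0^T\U(t)\,dt=U_k\le\frac12 .
\]
Each of the values $U_0,\dots,U_N$ occurs.
\item[(ii)] The manifold $\M_N$ is positively invariant, and there is $\delta=\delta(L)>0$ such that, for every $h_0$,
\[
 \dist_X\big(h(t),\M_N\big)\le C_Le^{-\delta t}\qquad\text{for all }t\ge1 .
\]
\item[(iii)] $\A\subset\M_N$. If $L$ is not an integer, the Hausdorff dimension of $\A$ equals $2N$, the number of linearly unstable modes.
\end{enumerate}
\end{theorem}

Thus, in one dimension, a sustained speed above that of the fastest pole solution can only be due to forcing. By Theorems~\ref{thm.speed} and~\ref{thm.sharp}, a bounded forcing can raise the speed to the order $\log^2L$, and no further.

\begin{remark}
Three questions remain open. Theorem~\ref{thm.sharp} shows that the exponent $3$ in \eqref{slope} cannot be replaced by a number smaller than $1$, but we do not know its optimal value. We do not know whether the averaged speed is bounded independently of $L$ when $d\ge2$ and $f=0$. Finally, Theorem~\ref{thm.1d} does not assert that each solution converges to a steady front.
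\end{remark}

\subsection{Strategy}
We follow the scheme used by De Nitti, Ignat and Quir\'os \cite[Section~3]{DIQ26} for convection--diffusion equations. They compare a two-point function of the solution with a barrier that is infinite at an earlier time. At a touching point diffusion has the right sign and convection supplies a coercive term. The outcome is a one-sided modulus of continuity that does not depend on the datum, and this modulus is then converted into a bound for the solution. In \eqref{eq.main} the operator $\Lambda$ has the wrong sign at every touching point, so the two-point function has to be chosen in such a way that convection can absorb it.

\smallskip\noindent\emph{The slope.} We work with second differences of $h$, for which the maximum principle only requires a bound on the size of $\Lambda h$. If slopes are at most $M$, this size is at most $CM\log(LM)$. Since the convective gain is quadratic, the one-sided modulus involves only the square root of that bound. Summing over scales gives $M\lesssim M^{1/2}\log^{3/2}(LM)$, and the estimate closes. Second differences are a classical tool for semiconcavity \cite{CS04}. One-sided estimates for the Burgers equation with a nonlocal source having an integrable kernel were obtained by M\ae hlen and Xue \cite{MX23}.

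\smallskip\noindent\emph{The speed.} We average the second point against the Poisson kernel at height $y$. Then $\Lambda$ becomes a derivative in $y$, and convection controls the square of the second derivative in $y$. The resulting inequality admits an explicit barrier of the form $y\log(1/y)$. That convection acts as a square on averaged increments was used by Dong, Du and Li \cite{DDL09} and by Castro, C\'ordoba and Gancedo \cite{CCG10} to prove blow-up.

\smallskip\noindent\emph{Optimality.} The inviscid equation has explicit steady fronts with two creases and arbitrarily large speed. When the speed is $\frac2{\pi^2}\log^2L$, both creases can be smoothed with a bounded error. Logarithmic profiles of this kind appear in \cite{TFH85,JD08}.

\smallskip\noindent\emph{The case $d=1$, $f=0$.} We apply the Cole--Hopf transformation and split $e^{-h/2}$ into factors with nonnegative and nonpositive frequencies, as in the bilinear form of the Benjamin--Ono equation \cite{Mat79}. The first factor solves a linear equation whose variable coefficients can only lower frequencies. Theorem~\ref{thm.slope} bounds these coefficients, so growth rates can be read from the diagonal.

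\subsection{Organization of the paper}
Section~\ref{sect-prelim} contains the local theory. Theorems~\ref{thm.slope} and~\ref{thm.speed} are proved in Sections~\ref{sect-slope} and~\ref{sect-speed}. The fronts of Theorem~\ref{thm.sharp} are constructed in Section~\ref{sect-sharp}, and Section~\ref{sect-1d} is devoted to Theorem~\ref{thm.1d}.

\section{Well-posedness and regularity at the viscous scale}\label{sect-prelim}

This section recalls the local theory and shows that a bound on the slope controls $\Lambda h$ up to a logarithm. We identify functions on $\TT$ with periodic functions on $\rr^d$, and denote by $[\,\cdot\,]_{1/2}$ the H\"older seminorm of exponent $\frac12$. By scaling, the heat kernel of $\rr^d$ gives, with constants independent of $L$,
\begin{equation}\label{heat}
\begin{gathered}
 \|\nabla e^{t\Delta}g\|_\infty+\|\Lambda e^{t\Delta}g\|_\infty\le Ct^{-1/2}\|g\|_\infty,\qquad [e^{t\Delta}g]_{1/2}\le Ct^{-1/4}\|g\|_\infty,\\
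 [\nabla e^{t\Delta}g]_{1/2}+[\Lambda e^{t\Delta}g]_{1/2}\le Ct^{-3/4}\|g\|_\infty .
\end{gathered}
\end{equation}

The next result is standard. It follows from the first estimate in \eqref{heat}, by a contraction argument for Duhamel's formula in $C([0,T];C^1(\TT))$ and parabolic bootstrapping; see \cite[Chapter~3]{Hen81}.

\begin{proposition}\label{local}
Problem \eqref{eq.main} has a unique maximal solution $h\in C([0,T^*);C^1(\TT))$. It is smooth for $t>0$, and up to $t=0$ if $h_0$ is smooth. It depends continuously on $h_0$, and $\|\nabla h(t)\|_\infty$ is unbounded on $[0,T^*)$ if $T^*<\infty$. If $f=0$, every Sobolev norm of $\nabla h(t)$ is bounded in terms of $L$ and of the supremum of $|\nabla h|$ on $[t-\frac12,t]\times\TT$.
\end{proposition}

\begin{lemma}\label{lem.visc}
Let $M\ge1$ and $M^{-2}\le t<T^*$, and assume that $|\nabla h|\le M$ on $[t-M^{-2},t]\times\TT$. Then
\begin{equation}\label{visc}
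 [\nabla h(t)]_{1/2}\le CM^{3/2},\qquad \|\Lambda h(t)\|_\infty\le CM\log(LM).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau:=M^{-2}$. By Duhamel's formula,
\[
 \nabla h(t)=e^{\tau\Delta}\nabla h(t-\tau)+\int_0^\tau\Big(\Lambda e^{s\Delta}\nabla h+\nabla e^{s\Delta}\big(f-\tfrac12|\nabla h|^2\big)\Big)(t-s)\,ds .
\]
Hence \eqref{heat} gives $[\nabla h(t)]_{1/2}\le CM\tau^{-1/4}+CM^2\tau^{1/4}\le CM^{3/2}$. For the second estimate we use
\[
 \Lambda h(x)=-c_d\int_{\rr^d}\frac{h(x+z)+h(x-z)-2h(x)}{|z|^{d+1}}\,dz .
\]
The numerator is bounded in absolute value by $CM^{3/2}|z|^{3/2}$, by $2M|z|$ and by $CML$. We use these bounds for $|z|<1/M$, for $1/M\le|z|\le L$ and for $|z|>L$, respectively.
\end{proof}

\section{One-sided estimates and the slope: proof of Theorem~\ref{thm.slope}}\label{sect-slope}

We first bound second differences of $h$ from above, and then sum these bounds over dyadic scales. From now on
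\[
 u:=\nabla h,\qquad \Top v:=v_t+u\cdot\nabla v-\Delta v,\qquad \delta_zg(x):=g(x+z)-g(x).
\]
The operator $\Top$ satisfies the maximum principle. Subtracting \eqref{eq.main} at $x$ from \eqref{eq.main} at $x+z$, and adding $u\cdot\delta_zu$ to both sides, we obtain the two-point identity
\begin{equation}\label{two.point}
 \Top\,\delta_zh=-\tfrac12|\delta_zu|^2+\delta_z(\Lambda h+f)\qquad\text{for every }z\in\rr^d .
\end{equation}
Both this section and the next one rest on it.

\subsection{A one-sided estimate}

\begin{proposition}\label{prop.second}
Let $0<\theta<t<T^*$ and $P>0$, and assume that $|\Lambda h+f|\le P$ on $[t-\theta,t]\times\TT$. Then
\begin{equation}\label{second}
 h(t,x+z)+h(t,x-z)-2h(t,x)\le\frac{|z|^2}\theta+4\sqrt P\,|z|\qquad\text{for all }x,z\in\rr^d .
\end{equation}
\end{proposition}

\begin{proof}
Let $z\neq0$, $0<\tau\le\theta$ and $\zeta:=z/\tau$. For $t-\tau\le s\le t$ set
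\[
 z(s):=(s-t+\tau)\zeta,\qquad w(s,\cdot):=\delta_{z(s)}h(s)+\delta_{-z(s)}h(s).
\]
By \eqref{two.point} and Young's inequality,
\[
 \Top w\le\zeta\cdot\big(\delta_{z(s)}u-\delta_{-z(s)}u\big)-\tfrac12|\delta_{z(s)}u|^2-\tfrac12|\delta_{-z(s)}u|^2+4P\le|\zeta|^2+4P .
\]
Since $w(t-\tau)=0$, the maximum principle gives $w(t)\le|z|^2/\tau+4P\tau$. The choice $\tau=\min\{\theta,|z|/(2\sqrt P)\}$ yields \eqref{second}.
\end{proof}

\subsection{From one-sided estimates to the slope}

\begin{lemma}\label{lem.improve}
Let $0<t<T^*$ and $M\ge\max\{1,2t^{-1/2}\}$, and assume that $|\nabla h|\le M$ on $[t/2,t]\times\TT$. Then
\begin{equation}\label{improve}
 \|\nabla h(t)\|_\infty\le C\Big(\frac Lt+M^{1/2}\log^{3/2}(LM)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Since $M^{-2}\le t/4$, Lemma~\ref{lem.visc} applies at every time in $[3t/4,t]$. Hence \eqref{second} holds with $\theta=t/4$ and $P=CM\log(LM)$.

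Let $e$ be a coordinate vector or its opposite, let $x\in\rr^d$, and set
\[
 r_k:=2\pi L\,2^{-k},\qquad q_k:=\frac{h(t,x+r_ke)-h(t,x)}{r_k},\qquad k\ge0 .
\]
By periodicity $q_0=0$. For $k\ge1$, estimate \eqref{second} at the point $x+r_ke$ gives
\[
 q_{k-1}-q_k=\frac{h(t,x+2r_ke)+h(t,x)-2h(t,x+r_ke)}{2r_k}\le\frac{2r_k}t+2\sqrt P .
\]
Let $n$ be the first integer with $r_n\le M^{-3}$, so that $n\le C\log(LM)$. By \eqref{visc} we have $|\partial_eh(t,x)-q_n|\le CM^{3/2}r_n^{1/2}\le C$. Summing over $1\le k\le n$, we get
\[
 -\partial_eh(t,x)\le C+\frac{4\pi L}t+2n\sqrt P .
\]
This holds for all $2d$ choices of $e$, which proves \eqref{improve}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.slope}]
Let $B(t):=L/t+\log^3L\ge1$. Fix $T<T^*$ and set
\[
 \Theta:=\max\Big\{1,\ \sup_{0<t\le T}\frac{\|\nabla h(t)\|_\infty}{B(t)}\Big\}<\infty .
\]
Let $0<t\le T$ and $M:=2\Theta B(t)$. Then $|\nabla h|\le M$ on $[t/2,t]\times\TT$, and $M^2\ge4B(t)\ge4/t$, so Lemma~\ref{lem.improve} applies. Since
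\[
 \log^{3/2}(LM)\le C\big(\log^{3/2}L+M^{1/4}\big)\le C\big(B(t)^{1/2}+M^{1/4}\big),
\]
estimate \eqref{improve} gives $\|\nabla h(t)\|_\infty\le C\Theta^{3/4}B(t)$. Hence $\Theta\le C\Theta^{3/4}$, that is, $\Theta\le C$. This proves \eqref{slope} for $t<T^*$, and then $T^*=\infty$ by Proposition~\ref{local}.

Let $f=0$. By \eqref{slope} and \eqref{visc}, all solutions lie, for $t\ge1$, in a fixed bounded subset of $C^{1,1/2}(\TT)/\rr$, which is relatively compact in $X$. A continuous semiflow with a compact absorbing set has a compact global attractor \cite[Chapter~I, Theorem~1.1]{Tem97}.
\end{proof}

\section{The speed: proof of Theorem~\ref{thm.speed}}\label{sect-speed}

In the previous section $\Lambda h$ was estimated in absolute value. The speed is governed only by an upper bound for
\[
 A:=-\Lambda h .
\]
In this section we derive a closed inequality for an averaged two-point function whose derivative at $y=0$ is $A$, and we compare this function with a barrier.

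By Theorem~\ref{thm.slope} we may fix $M:=C\log^3L\ge1$ such that $|u|\le M$ for $t\ge L$. Then \eqref{visc} holds for $t\ge t_0:=L+1$, and we only consider such times.

\subsection{The averaged two-point function}
Let $k_y(z)=c_d'\,y\,(y^2+|z|^2)^{-(d+1)/2}$ be the Poisson kernel, that is, the kernel of $e^{-y\Lambda}$. It has mass one and satisfies
\begin{equation}\label{poisson}
 |\nabla_zk_y|+|\partial_yk_y|\le Cy^{-1}k_y .
\end{equation}
For $y>0$ we define
\[
 V(t,x,y):=\int_{\rr^d}k_y(z)\,\delta_zh(t,x)\,dz=\big(e^{-y\Lambda}h-h\big)(t,x).
\]
Thus $V_y=e^{-y\Lambda}A$, and $V\to0$, $V_y\to A$ as $y\downarrow0$.

\begin{lemma}\label{lem.V}
There are constants $c_0,c_1,C_0>0$, depending only on $d$ and $F$, such that, with $y_0:=c_0M^{-3}\le1$ and $Y:=C_0ML\ge3$, the following holds for $t\ge t_0$ and $x\in\TT$:
\begin{gather}
 \Top V\le-c_1\,y^2V_{yy}^2+A-V_y+2F\qquad\text{for all }y>0,\label{V.ineq}\\
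 \Big|\frac{V(t,x,y_0)}{y_0}-A\Big|\le1,\qquad |V_y(t,x,y_0)-A|\le1,\qquad |V_y(t,x,Y)|\le1 .\label{V.bdry}
\end{gather}
\end{lemma}

\begin{proof}
Let $D^2:=\int k_y(z)|\delta_zu|^2\,dz$. Averaging \eqref{two.point} against $k_y$ gives
\begin{equation}\label{V.eq}
 \Top V=-\tfrac12D^2+A-V_y+\big(e^{-y\Lambda}f-f\big).
\end{equation}
Since $e^{-y\Lambda}h$ is harmonic in $(x,y)$ and $\nabla k_y$ has integral zero,
\[
 V_{yy}=-\operatorname{div}e^{-y\Lambda}u=\int\nabla k_y(z)\cdot\delta_zu\,dz .
\]
By \eqref{poisson} it follows that $y|V_{yy}|\le C\int k_y|\delta_zu|\,dz$. The Cauchy--Schwarz inequality then gives $y|V_{yy}|\le CD$, and \eqref{V.ineq} follows from \eqref{V.eq}.

Using \eqref{visc} instead, we get $y|V_{yy}|\le CM^{3/2}y^{1/2}$. Therefore $|V_y-A|\le CM^{3/2}y^{1/2}\le1$ for $0<y\le y_0$, provided that $c_0$ is small. This proves the first two bounds in \eqref{V.bdry}. Finally, $|V_y|\le Cy^{-1}\osc h(t)\le CML/y$ by \eqref{poisson}, which gives the third one if $C_0$ is large.
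\end{proof}

\subsection{The barrier}
Let $\ell:=\log(Y/y_0)$, so that $1\le\ell\le C\log L$. For $y_0\le y\le Y$ and $t>t_0$ we set
\[
 \omega(y):=\ell\,y\Big(2+\log\frac Yy\Big),\qquad \mu(t):=\mu_0\Big(1+\frac Y{t-t_0}\Big),\qquad \mu_0:=3+\frac{6+2F}{c_1}.
\]
A direct computation gives
\begin{equation}\label{barrier}
\begin{gathered}
 \omega'=\frac\omega y-\ell\ge\ell,\qquad \omega''=-\frac\ell y,\qquad \frac{\omega(y_0)}{y_0}\le3\ell^2,\\
 0<\omega\le2\ell Y,\qquad |\mu'|\le\frac{\mu^2}{\mu_0Y}.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop.barrier}
We have $V(t,x,y)<\mu(t)\,\omega(y)$ for all $t>t_0$, $x\in\TT$ and $y\in[y_0,Y]$.
\end{proposition}

\begin{proof}
The inequality holds for $t$ close to $t_0$, because $V$ is bounded and $\mu(t)\to\infty$ as $t\downarrow t_0$. If it fails, there is a first time $t$ at which $V-\mu\omega$ vanishes, at some point $(x,y)$. At this time $V\le\mu\omega$ on $\TT\times[y_0,Y]$.

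We first exclude the endpoints. If $y=y_0$, then $V_y\le\mu\omega'(y_0)$. On the other hand, by \eqref{V.bdry} and \eqref{barrier},
\[
 V_y\ge\frac V{y_0}-2=\mu\frac{\omega(y_0)}{y_0}-2=\mu\omega'(y_0)+\mu\ell-2>\mu\omega'(y_0),
\]
a contradiction. If $y=Y$, then $V_y\ge\mu\omega'(Y)\ge\mu\ell>1$, which contradicts \eqref{V.bdry}.

Hence $y_0<y<Y$. The first- and second-order conditions at the touching point give
\[
 V_y=\mu\omega'>0,\qquad yV_{yy}\le-\mu\ell,\qquad \Top V\ge\mu'\omega\ge-\frac{2\ell\mu^2}{\mu_0}.
\]
The nonlocal term is controlled by the barrier at $y_0$:
\begin{equation}\label{A.bound}
 A(t,x)\le\frac{V(t,x,y_0)}{y_0}+1\le3\mu\ell^2+1 .
\end{equation}
Inserting these relations in \eqref{V.ineq}, we obtain
\[
 c_1\mu^2\ell^2\le\frac{2\ell\mu^2}{\mu_0}+3\mu\ell^2+1+2F .
\]
We divide by $\mu^2\ell^2$ and use that $\mu\ge\mu_0\ge1$ and $\ell\ge1$. This gives $c_1\le(6+2F)/\mu_0$, which contradicts the choice of $\mu_0$.
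\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.speed}]
By Proposition~\ref{prop.barrier}, estimate \eqref{A.bound} holds for all $t>t_0$ and $x\in\TT$. For $t\ge T_L\ge t_0+Y$ we have $\mu\le2\mu_0$, so that $A\le C\log^2L$. This is \eqref{one.sided.Lambda}.

For such times $\Top h=\frac12|u|^2-A+f\ge-C\log^2L$. By the maximum principle,
\[
 \min h(t+T)\ge\min h(t)-CT\log^2L .
\]
Together with \eqref{speed}, this yields
\[
 \int_t^{t+T}\U\,ds\le\mean{h(t)}-\mean{h(t+T)}+FT\le\osc h(t)+CT\log^2L .
\]
Since $\osc h(t)\le CML\le CT$ for $T\ge T_L$, estimate \eqref{speed.bound} follows.
\end{proof}

\section{Fast steady fronts: proof of Theorem~\ref{thm.sharp}}\label{sect-sharp}

It suffices to treat $d=1$, since a solution depending on one variable is a solution in every dimension. In this section constants are absolute and $L$ is large. We build an approximate front, and then correct it near its main crease.

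Let $\Hil$ be the Hilbert transform on $\TT$, with symbol $-i\sgn\xi$ and kernel $\frac1{2\pi L}\cot\frac x{2L}$, so that $\Lambda=\Hil\partial_x$. Let $B:=\frac2\pi\log L$. It is enough to find a smooth odd function $v$ on $\TT$ for which
\begin{equation}\label{residual}
 \mathcal R[v]:=\tfrac12v^2-v_x-\Hil v-\tfrac12B^2
\end{equation}
is bounded independently of $L$. Indeed, $v$ then has a periodic primitive $\phi$, and $\phi-\frac12B^2t$ solves \eqref{eq.main} with $f=\mathcal R[v]$.

\subsection{The approximate front}
Let $\sigma$ be smooth and odd, and set
\[
 m:=B+\Hil\sigma,\qquad v_0:=\sigma m .
\]
Since $(\sigma+i\Hil\sigma)^2$ has only positive frequencies, we have the classical identity $2\Hil(\sigma\Hil\sigma)=(\Hil\sigma)^2-\sigma^2$. Hence $\Hil v_0=\frac12(m^2-B^2-\sigma^2)$, and
\begin{equation}\label{r}
 r:=\mathcal R[v_0]=-\tfrac12(1-\sigma^2)m^2-\sigma_xm-\sigma m_x+\tfrac12\sigma^2 .
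\end{equation}
This suggests taking for $\sigma$ a smoothed square wave.

Fix an even cut-off $\chi\in C_c^\infty(-2,2)$, nonincreasing on $[0,2]$ and equal to $1$ on $[-1,1]$. Fix also a smooth, odd, nondecreasing function $s$ with $s=1$ on $[1,\infty)$. Let
\[
 \kappa:=\tfrac4\pi\log L+\tfrac2\pi\log\log L .
\]
We take for $\sigma$ the odd periodic function given by
\[
 \sigma(x):=\begin{cases}-1+\chi(x)\big(1-\tanh\frac{\kappa x}2\big),&0\le x\le2,\\ s(x-\pi L),&2\le x\le\pi L .\end{cases}
\]
It is smooth, and it equals $-\tanh\frac{\kappa x}2$ on $[-1,1]$. The functions $m$ and $r$ are even, and $v_0$ is odd.

\begin{lemma}\label{lem.r}
For large $L$ we have
\[
 \frac\kappa2\le m\le2\kappa\quad\text{and}\quad|r|\le\frac{C\kappa}{1+\kappa|x|}\qquad\text{for }|x|\le2,
\]
and $|r|\le C$ for $1\le|x|\le\pi L$.
\end{lemma}

\begin{proof}
We can write $\sigma_x(x)=-2\rho_1(x)+2\rho_2(x-\pi L)$ on $\TT$, where $\rho_1$ and $\rho_2=s'/2$ are even probability densities supported in $[-2,2]$, and $\kappa\rho_1+|\rho_1'|\le C\kappa^2e^{-\kappa|x|}$. Moreover,
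\[
 \Hil\sigma(x)=\frac1\pi\int_\TT\log\Big|\sin\frac{x-y}{2L}\Big|\,\sigma_x(y)\,dy .
\]
We use two elementary facts. First, for $|x|\le\pi L+2$ the function $\log|\sin\frac x{2L}|-\log\frac{|x|}L$ is bounded, and its derivative is $O(1/L)$. Second, let $\varrho$ be a probability density on $\rr$ with $\varrho+|\varrho'|\le Ce^{-|\xi|}$. Then $\log|\cdot|*\varrho=\log(1+|\xi|)+O(1)$, and the derivative of this convolution is $O(1/(1+|\xi|))$.

We apply the second fact to $\kappa^{-1}\rho_1(\cdot/\kappa)$ and to $\rho_2$. For $|x|\le\pi L$ and $x^*:=\pi L-|x|$, we obtain
\begin{equation}\label{m}
 m=\frac2\pi\log\frac{L(1+x^*)}{|x|+1/\kappa}+O(1),\qquad |m_x|\le\frac{C\kappa}{1+\kappa|x|}+C .
\end{equation}
The definition of $\kappa$ gives $\frac2\pi\log(L^2\kappa)=\kappa+O(1)$. Hence
\begin{equation}\label{m.kappa}
 |m-\kappa|\le C\log(2+\kappa|x|)\qquad\text{for }|x|\le2,
\end{equation}
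which proves the bounds on $m$.

Let $1\le|x|\le\pi L$. The last two terms in \eqref{r} are bounded, by \eqref{m}. The first two vanish unless $|x|\le2$ or $x^*\le1$. If $|x|\le2$ they are $O(\kappa^2e^{-\kappa})$, and if $x^*\le1$ they are bounded because $m=O(1)$ there. Thus $|r|\le C$. This also gives the first bound on $r$ for $1\le|x|\le2$.

For $|x|\le1$ we have $\sigma_x=-\frac\kappa2(1-\sigma^2)$, so that
\[
 r=\tfrac12(1-\sigma^2)\,m\,(\kappa-m)-\sigma m_x+\tfrac12\sigma^2 .
\]
Since $1-\sigma^2\le4e^{-\kappa|x|}$, the bound on $r$ follows from \eqref{m} and \eqref{m.kappa}.
\end{proof}

\subsection{The correction}

\begin{proof}[Proof of Theorem~\ref{thm.sharp}]
Let $w$ be the solution on $[-2,2]$ of
\[
 w_x=v_0w+r,\qquad w(0)=0 .
\]
It is smooth and odd. By Lemma~\ref{lem.r}, $-2\kappa\le v_0\le0$ on $[0,2]$, and $v_0\le-c\kappa$ on $[1/\kappa,2]$ for some $c>0$. Hence, for $0\le x\le2$,
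\[
 |w(x)|\le C\int_0^xe^{-c\kappa(x-y)}\frac{\kappa\,dy}{1+\kappa y}\le\frac C{1+\kappa x},\qquad |w_x(x)|\le C\kappa .
\]
Let $W:=\chi w$, extended periodically, and let $v:=v_0+W$. By \eqref{residual} and the equation for $w$,
\[
 \mathcal R[v]=(1-\chi)\,r-\chi'w+\tfrac12W^2-\Hil W .
\]
The first three terms are bounded, by Lemma~\ref{lem.r} and the bound on $w$. For the last one we split the singular integral at distance $1/\kappa$, and apply the Cauchy--Schwarz inequality to the outer part:
\[
 \|\Hil W\|_\infty\le C\kappa^{-1}\|W_x\|_\infty+C\kappa^{1/2}\|W\|_{L^2(-2,2)}\le C .
\]
Thus $|\mathcal R[v]|\le F_0$ with an absolute constant. Since $\frac12B^2=\frac2{\pi^2}\log^2L$, this is the required front, and the lower bound on $\U$ follows from \eqref{speed}.
\end{proof}

\section{The case \texorpdfstring{$d=1$, $f=0$}{d=1, f=0}: proof of Theorem~\ref{thm.1d}}\label{sect-1d}

We first rewrite the equation as a triangular system, and then read the three statements from its diagonal. In this section $d=1$, $f=0$, and we normalize the solution by $\mean{h(1)}=0$. Let $e_k:=e^{ikx/L}$, let $\Pi_{\ge k}$ and $\Pi_{<k}$ be the projections onto the corresponding modes, let $\|g\|:=\mean{|g|^2}^{1/2}$, and set
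\[
 \lambda_k:=\frac kL-\frac{k^2}{L^2}=\frac{U_k}2 .
\]

\subsection{The triangular system}
The function $g:=-h/2$ solves $g_t=g_{xx}+g_x^2+\Lambda g$. We define
\[
 p:=\Pi_{\ge0}\,g,\qquad n:=\Pi_{<0}\,g,\qquad G:=e^p=\sum_{k\ge0}c_k(t)\,e_k .
\]
Then $c_0=e^{-\mean h/2}$. Since $g$ is real, $n=\bar p-\mean g$, and therefore
\begin{equation}\label{factor}
 e^{-h/2}=G\,e^n=c_0\,|G/c_0|^2 .
\end{equation}
It follows that $h\in\M_N$ if and only if $\Pi_{\ge N+1}G=0$. One implication is clear from the last expression in \eqref{factor}. The other one follows from $G=e^{-h/2}e^{-n}$, because $e^{-n}$ has no positive frequencies.

By \eqref{speed},
\begin{equation}\label{c0}
 \frac d{dt}\log c_0=\tfrac12\,\U\ge0,\qquad c_0(1)=1 .
\end{equation}
By Theorem~\ref{thm.slope} and Proposition~\ref{local}, every Sobolev norm of $h-\mean h$ is bounded for $t\ge1$ by a constant that does not depend on $h_0$. The same is then true of $G/c_0=e^{p-\mean p}$, and
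\begin{equation}\label{G.bounds}
 C_L^{-1}\le|G/c_0|\le C_L\qquad\text{for }t\ge1 .
\end{equation}

\begin{lemma}\label{lem.triang}
Let $E_k(t):=\|\Pi_{\ge k}G(t)\|$. There is an integer $K=K(L)>L$ such that, for $t\ge1$,
\begin{equation}\label{triang}
 E_K(t)\le C_Le^{-t},\qquad |c_k'-\lambda_kc_k|\le C_LE_{k+1}\quad\text{for }0\le k<K .
\end{equation}
Moreover, if $h_0$ is smooth and $E_k(0)=0$, then $E_k(t)=0$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Since $\Lambda g=-ip_x+in_x$, the equation for $g$ reads
\begin{equation}\label{pn}
 p_t=p_{xx}+p_x^2-ip_x+ap_x+b,\qquad a:=2n_x,\qquad b:=n_{xx}+n_x^2+in_x-n_t .
\end{equation}
Both $a$ and $b$ have only negative frequencies. Applying $\Pi_{<0}$ to \eqref{pn} we find that $b=-\Pi_{<0}(ap_x)$. Hence $|a|+|a_x|+|b|\le C_L$ for $t\ge1$. Multiplying \eqref{pn} by $G$, we obtain the linear equation
\begin{equation}\label{G.eq}
 G_t=G_{xx}-iG_x+aG_x+bG .
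\end{equation}
The operator $\partial_x^2-i\partial_x$ multiplies $e_k$ by $\lambda_k$, while multiplication by $a$ or by $b$ strictly lowers frequencies.

Therefore, for $k\ge0$, the function $Z:=\Pi_{\ge k}G$ solves the closed equation
\[
 Z_t=Z_{xx}-iZ_x+\Pi_{\ge k}(aZ_x+bZ).
\]
We test it with $\bar Z$, and use Young's inequality and $\|Z_x\|\ge\frac kL\|Z\|$. This gives
\begin{equation}\label{tail}
 \frac12\frac d{dt}E_k^2\le\Big(\tfrac12(1+\|a\|_\infty)^2+\|b\|_\infty-\frac{k^2}{2L^2}\Big)E_k^2 .
\end{equation}
The last statement of the lemma follows by Gronwall's inequality. If $k=K$ is large, the bracket in \eqref{tail} is at most $-1$ for $t\ge1$. Since $E_K(1)\le C_L$ by \eqref{G.bounds}, this proves the first estimate in \eqref{triang}.

For the second one, let now $Z:=\Pi_{\ge k+1}G$. By \eqref{G.eq}, $c_k'-\lambda_kc_k$ is the $k$-th Fourier coefficient of
\[
 aZ_x+bZ=(aZ)_x+(b-a_x)Z .
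\]
Its modulus is at most $\big(\frac kL\|a\|_\infty+\|b-a_x\|_\infty\big)\|Z\|\le C_LE_{k+1}$.
\end{proof}

\subsection{The asymptotic speed}

\begin{proof}[Proof of Theorem~\ref{thm.1d}\,\textup{(i)}]
Let $\gamma_k:=\limsup_{t\to\infty}t^{-1}\log E_k(t)\in[-\infty,\infty]$. We prove by downward induction on $k\le K$ that
\begin{equation}\label{alternative}
 \text{either}\quad\gamma_k<0,\qquad\text{or}\quad\lim_{t\to\infty}\frac{\log E_k(t)}t=\lambda_j\quad\text{for some }j\ge k .
\end{equation}
For $k=K$ this is given by \eqref{triang}. Assume that it holds for $k+1$. By \eqref{triang},
\begin{equation}\label{ode}
 \big|(e^{-\lambda_kt}c_k)'\big|\le C_Le^{-\lambda_kt}E_{k+1}.
\end{equation}
If $\lambda_k\le\gamma_{k+1}$, we integrate \eqref{ode} over $(1,t)$ and obtain
\begin{equation}\label{small}
 \limsup_{t\to\infty}\,t^{-1}\log|c_k(t)|\le\gamma_{k+1}.
\end{equation}
If $\lambda_k>\gamma_{k+1}$, the right-hand side of \eqref{ode} is integrable, so $e^{-\lambda_kt}c_k$ has a limit. When this limit is zero, integration over $(t,\infty)$ gives \eqref{small} again. When it is not zero, $t^{-1}\log E_k\to\lambda_k$, because $E_k^2=|c_k|^2+E_{k+1}^2$. The same identity shows that, whenever \eqref{small} holds, $E_k$ inherits \eqref{alternative} from $E_{k+1}$. This completes the induction.

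By \eqref{c0} and \eqref{G.bounds}, $1\le c_0\le E_0\le C_Lc_0$ for $t\ge1$. Hence $\gamma_0\ge0$, and \eqref{alternative} gives $t^{-1}\log c_0\to\lambda_j\ge0$ for some $j\ge0$. Necessarily $j\le N$, and, by \eqref{c0}, the time average of $\U$ converges to $2\lambda_j=U_j$.

It remains to see that all the values occur. The value $0$ is attained by $h\equiv0$. For $0<k<L$ let $\xi:=k/L$ and $\rho:=\big(\frac{1-\xi}{1+\xi}\big)^{1/2}$, and consider the classical profile $\psi:=|1+\rho e_k|^2$ of \cite{TFH85}. We have
\[
 \psi_{xx}=-2\rho\xi^2\cos\xi x,\qquad \psi\,\Lambda\log\psi=2\xi\rho\,(\rho+\cos\xi x),
\]
and the sum of these two functions equals $\lambda_k\psi$. Hence $h=-2\log\psi-U_kt$ solves \eqref{eq.main}.
\end{proof}

\subsection{The inertial manifold and the attractor}

\begin{proof}[Proof of Theorem~\ref{thm.1d}\,\textup{(ii)} and \textup{(iii)}]
The invariance of $\M_N$, known since \cite{LC82,TFH85}, is the last statement of Lemma~\ref{lem.triang} with $k=N+1$.

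Let $\delta:=\frac14\min\{1,-\lambda_{N+1}\}>0$. For $k\ge N+1$ we have $\lambda_k\le\lambda_{N+1}\le-4\delta$. We integrate \eqref{ode} over $(1,t)$ for $k=K-1,\dots,N+1$ in turn, starting from the bound on $E_K$ in \eqref{triang}. This gives $E_{N+1}(t)\le C_Le^{-2\delta t}$. Write $G/c_0=Q+R$, where $R:=\Pi_{\ge N+1}G/c_0$. Since $c_0\ge1$,
\begin{equation}\label{R.decay}
 \|R(t)\|\le C_Le^{-2\delta t}\qquad\text{for all }t\ge1 .
\end{equation}
Interpolating with the uniform bound in $H^4$, we obtain $\|R\|_{C^1}\le C_L\|R\|_{H^2}\le C_Le^{-\delta t}$.

By \eqref{G.bounds}, $|Q|$ is therefore bounded away from zero after a time depending only on $L$. From then on $-2\log|Q|^2$ belongs to $\M_N$, and, by \eqref{factor}, its distance to $h$ in $X$ is at most $C_Le^{-\delta t}$. For the remaining times $t\ge1$ the estimate in (ii) follows from \eqref{slope}, because $0\in\M_N$.

Let $h_*\in\A$. Since $\A$ is invariant, for every $t\ge1$ the function $h_*$ is the value at time $t$ of some solution. The remainder $R$ depends only on $h_*$, and the constant in \eqref{R.decay} does not depend on the solution. Letting $t\to\infty$ we get $R=0$, that is, $h_*\in\M_N$. Hence $\A\subset\M_N$, and the Hausdorff dimension of $\A$ is at most $2N$.

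Finally, suppose that $L$ is not an integer. The linearization at $0$ has the eigenvalues $\lambda_k\neq0$, $k\ge1$, each of multiplicity two, and those with $k\le N$ are the positive ones. By the unstable manifold theorem \cite[Theorem~5.2.1]{Hen81}, the points whose backward orbit tends to $0$ contain a graph over an open subset of the unstable eigenspace, which has dimension $2N$. These points belong to $\A$. The projection onto that eigenspace is Lipschitz on $X$, so the dimension of $\A$ is at least $2N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CS04}
P.~Cannarsa and C.~Sinestrari.
\newblock {\em Semiconcave functions, Hamilton--Jacobi equations, and optimal control}.
\newblock Birkh\"auser, Boston, 2004.

\bibitem{CCG10}
A.~Castro, D.~C\'ordoba, and F.~Gancedo.
\newblock Singularity formations for a surface wave model.
\newblock {\em Nonlinearity}, 23, 2010. arXiv:1004.3975.

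\bibitem{DIQ26}
N.~De~Nitti, L.~I. Ignat, and F.~Quir\'os.
\newblock Convection--diffusion equations with non-integrable initial data.
\newblock Preprint, arXiv, November 2026.

\bibitem{DDL09}
H.~Dong, D.~Du, and D.~Li.
\newblock Finite time singularities and global well-posedness for fractal Burgers equations.
\newblock {\em Indiana Univ. Math. J.}, 58:807--821, 2009.

\bibitem{GJO15}
M.~Goldman, M.~Josien, and F.~Otto.
\newblock New bounds for the inhomogenous Burgers and the Kuramoto--Sivashinsky equations.
\newblock {\em Comm. Partial Differential Equations}, 40:2237--2265, 2015.

\bibitem{Goo94}
J.~Goodman.
\newblock Stability of the Kuramoto--Sivashinsky and related systems.
\newblock {\em Comm. Pure Appl. Math.}, 47:293--306, 1994.

\bibitem{GH15}
R.~Granero-Belinch\'on and J.~K. Hunter.
\newblock On a nonlocal analog of the Kuramoto--Sivashinsky equation.
\newblock {\em Nonlinearity}, 28:1103--1133, 2015.

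\bibitem{GS90}
S.~Gutman and G.~I. Sivashinsky.
\newblock The cellular nature of hydrodynamic flame instability.
\newblock {\em Phys. D}, 43:129--139, 1990.

\bibitem{Hen81}
D.~Henry.
\newblock {\em Geometric theory of semilinear parabolic equations}, volume 840 of {\em Lecture Notes in Mathematics}.
\newblock Springer, Berlin, 1981.

\bibitem{Ibd21}
H.~Ibdah.
\newblock Strong solutions to a modified Michelson--Sivashinsky equation.
\newblock {\em Commun. Math. Sci.}, 19, 2021.

\bibitem{JD08}
G.~Joulin and B.~Denet.
\newblock Sivashinsky equation for corrugated flames in the large-wrinkle limit.
\newblock {\em Phys. Rev. E}, 78:016315, 2008.

\bibitem{Kar02}
V.~Karlin.
\newblock Cellular flames may exhibit a non-modal transient instability.
\newblock {\em Proc. Combust. Inst.}, 29:1537--1542, 2002.

\bibitem{LC82}
Y.~C. Lee and H.~H. Chen.
\newblock Nonlinear dynamical models of plasma turbulence.
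\newblock {\em Phys. Scripta}, T2:41--47, 1982.

\bibitem{MX23}
O.~I.~H. M\ae hlen and J.~Xue.
\newblock One-sided H\"older regularity of global weak solutions of negative order dispersive equations.
\newblock {\em J. Differential Equations}, 2023. arXiv:2107.01039.

\bibitem{Mat79}
Y.~Matsuno.
\newblock Exact multi-soliton solution of the Benjamin--Ono equation.
\newblock {\em J. Phys. A}, 12:619--621, 1979.

\bibitem{MS77}
D.~M. Michelson and G.~I. Sivashinsky.
\newblock Nonlinear analysis of hydrodynamic instability in laminar flames. II. Numerical experiments.
\newblock {\em Acta Astronaut.}, 4:1207--1221, 1977.

\bibitem{NST85}
B.~Nicolaenko, B.~Scheurer, and R.~Temam.
\newblock Some global dynamical properties of the Kuramoto--Sivashinsky equations: nonlinear stability and attractors.
\newblock {\em Phys. D}, 16:155--183, 1985.

\bibitem{OGKP97}
Z.~Olami, B.~Galanti, O.~Kupervasser, and I.~Procaccia.
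\newblock Random noise and pole dynamics in unstable front propagation.
\newblock {\em Phys. Rev. E}, 55:2649--2663, 1997.

\bibitem{Ott09}
F.~Otto.
\newblock Optimal bounds on the Kuramoto--Sivashinsky equation.
\newblock {\em J. Funct. Anal.}, 257:2188--2245, 2009.

\bibitem{Siv77}
G.~I. Sivashinsky.
\newblock Nonlinear analysis of hydrodynamic instability in laminar flames. I. Derivation of basic equations.
\newblock {\em Acta Astronaut.}, 4:1177--1206, 1977.

\bibitem{Tem97}
R.~Temam.
\newblock {\em Infinite-dimensional dynamical systems in mechanics and physics}.
\newblock Springer, New York, second edition, 1997.

\bibitem{TFH85}
O.~Thual, U.~Frisch, and M.~H\'enon.
\newblock Application of pole decomposition to an equation governing the dynamics of wrinkled flame fronts.
\newblock {\em J. Physique}, 46:1485--1494, 1985.

\bibitem{VM00}
D.~Vaynblat and M.~Matalon.
\newblock Stability of pole solutions for planar propagating flames. I, II.
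\newblock {\em SIAM J. Appl. Math.}, 60:679--702 and 703--728, 2000.

\end{thebibliography}

\end{document}
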